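\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\title{Global Cauchy Problem for Expanding Liquid Shells and Drops}
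\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euler equations for a bounded body of incompressible liquid in vacuum are locally well-posed, but their known global solutions form special families. We prove that, in three dimensions, open sets of data without any symmetry give solutions that remain smooth for all later times. Thin expanding shells around an arbitrary closed surface are stable under irrotational perturbations in Sobolev spaces. Affine motions of ellipsoids that flatten into a disc are stable under analytic perturbations with vorticity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History of the problem}

The motion of a finite mass of ideal liquid is among the oldest free boundary problems. Dirichlet \cite{Dir} found solutions in which the liquid remains an ellipsoid. Such flows, as well as radial motions of liquid rings and layers, were studied by Ovsyannikov \cite{Ovs}; see \cite{And} for linearized stability questions. The local Cauchy theory is now well understood \cite{Wu99,Lin,CS07,IPTT}. It is also known that smooth solutions can break down, by self-intersection \cite{CCFGG,CS14} or by collapse of a cavity \cite{LY}.

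The global existence theorems for water waves \cite{Wu11,GMS,IP,AD,DIPP} concern irrotational flows under an unbounded surface, and they rely on dispersion. With vorticity, one has lower bounds on the lifespan in terms of its size \cite{GP}. Compact surfaces give no dispersive decay. There one has long but finite lifespans \cite{BMSW,BD} and special global solutions, such as steady states or, with surface tension, their stable manifolds \cite{SY,SZ}.

The work closest to ours begins with Sideris \cite{Sid}, who studied global affine motions of both compressible and incompressible fluids in vacuum. In the compressible case their nonlinear stability was proved by Had\v zi\'c--Jang \cite{HJ} and Shkoller--Sideris \cite{SS}. These proofs use that a gas expands in every direction and its density decays. A liquid keeps its volume, so it can only spread by becoming thin, and its geometry degenerates. To our knowledge, no incompressible affine motion has been proved stable, and it was not known whether any open set of data for a bounded liquid body leads to global smooth solutions. We give such open sets in two settings.

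\subsection{Setting of the problem}

The liquid occupies a bounded connected domain $\Omega(t)\subset\R^3$, whose points are denoted by $X$. There is no gravity and no surface tension. The velocity $u$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\left\{\begin{array}{ll}
\partial_tu+u\cdot\nabla u+\nabla P=0,\quad \diver u=0,&\text{in }\Omega(t),\\[0.5ex]
P=0\ \text{ and the boundary moves with }u,&\text{on }\partial\Omega(t).
\end{array}\right.
\end{equation}
The initial time is $t=1$. Multiplying $u$ by a constant only rescales time, so a small velocity does not help.

\subsubsection{Shells}
Let $M\subset\R^3$ be a smooth closed connected surface with unit normal $\nu$. We write the points near $M$ as $\Theta(x,q)=x+r(x,q)\nu(x)$, where $r(x,0)=0$ and $r$ is increasing in $q$ and chosen so that Lebesgue measure equals $dq\,dS(x)$. Given functions $\eta$ and $h>0$ on $M$ and a number $\mu>0$, set
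\begin{equation}\label{shell}
\zeta=\eta+z\mu h,\qquad \Psi(x,z)=\Theta(x,\zeta(x,z)),\qquad (x,z)\in\cS:=M\times[0,1].
\end{equation}
The interior of $\Psi(\cS)$ is the \emph{shell with parameters} $(\eta,h,\mu)$. The vector fields $Z_i=e_i\times\nu$, $i=1,2,3$, are tangent to $M$. For a word $\alpha$ in the letters $1,2,3$, let $Z^\alpha$ be the corresponding product of derivations, and put
\[
\|f\|_k=\sum_{|\alpha|\le k}\|Z^\alpha f\|_{L^2(\cS)},\qquad |f|_k=\sum_{|\alpha|\le k}\|Z^\alpha f\|_{L^\infty(\cS)}.
\]

\subsubsection{Affine motions}
Let $\B$ be the unit ball and $A(t)\in SL(3,\R)$. The flow $X=A(t)a$, $a\in\B$, solves \eqref{euler} when
\begin{equation}\label{affine}
\ddot A=\frac{\tr\big((\dot AA^{-1})^2\big)}{|A^{-1}|^2}\,A^{-T},
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm. We call this affine motion \emph{flattening} if $\dot A(t)$ converges, as $t\to\infty$, to a matrix $A_\infty$ of rank two. An example is $A=\operatorname{diag}(c,c,c^{-2})$ with $\dot c(1)>0$, for which $\dot c^2(1+2c^{-6})$ is constant.

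\subsection{Self-similar formulation}
Set $t=e^s$, $X=ty$, $u=y+v(s,y)$ and $P=p(s,y)$. With $D_s=\partial_s+v\cdot\nabla$, the system \eqref{euler} becomes
\begin{equation}\label{ss}
D_sv+v+\nabla p=0,\qquad \diver v=-3\qquad\text{in }t^{-1}\Omega(t).
\end{equation}
The boundary moves with $v$, and $p$ vanishes on it. Taking the divergence gives
\begin{equation}\label{poisson}
-\Delta p=F:=\tr\big((\nabla v)^2\big)-3.
\end{equation}
This change of variables is related to the projective transformation used by Serre \cite{Ser} for gases. It produces a damping term, while the volume of the domain decays like $e^{-3s}$.

\subsection{Main results}

\begin{theorem}\label{thm-shell}
For every $M$ there exist $N\in\mathbb N$ and $\delta_0,C>0$ with the following property. Let $\Omega(1)$ be a shell with smooth parameters $(\eta_0,h_0,\mu_0)$ and map $\Psi_0$. Let $u_0$ be smooth on its closure, with $\diver u_0=0$, $\curl u_0=0$ and
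\begin{equation}\label{small}
\delta:=\mu_0+\|\eta_0\|_N+\|h_0-1\|_N+\|u_0\circ\Psi_0-\Psi_0\|_N<\delta_0 .
\end{equation}
Then \eqref{euler} has a unique smooth solution for all $t\ge1$. The set $t^{-1}\Omega(t)$ is a shell with parameters $(\eta(t),h(t),\mu_0t^{-3})$, and
\[
\|\eta\|_{12}+\|h-1\|_{12}\le C\delta^{1/2},\qquad |u-X/t|\le C\delta t^{-1},\qquad |\nabla P|\le C\mu_0t^{-4}.
\]
Moreover $\eta(t)$ and $h(t)$ converge in $H^{12}(M)$ as $t\to\infty$.
\end{theorem}

Among smooth irrotational data, condition \eqref{small} is open for the $H^{N+1}$ topology of the boundary and the velocity. It is satisfied by some data for every $M$, of any genus (Section \ref{sec-examples}).

\begin{corollary}\label{cor-sphere}
Consider a spherical shell $R_-<|X|<R_+$ of any thickness, with initial velocity $cX/|X|^3$, $c>0$. All smooth irrotational data sufficiently close to it in $H^{N+2}$ give global smooth solutions.
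\end{corollary}

The second theorem concerns drops and allows vorticity.

\begin{theorem}\label{thm-drop}
Let $A$ be a flattening affine motion, with velocity $u^*$. There exist $R,\delta_0,C>0$ with the following property. Let $g$ and $f=(f_1,f_2,f_3)$ be holomorphic on $\{a\in\C^3:|a|<R\}$ and real on $\R^3$, with $\delta:=\sup|g|+\sup|f|<\delta_0$. Take the data
\[
\Omega(1)=A(1)\{a\in\R^3:|a|<2,\ |a|^2<1+g(a)\},\qquad u_0(A(1)a)=\dot A(1)a+f(a),
\]
and assume $\diver u_0=0$. Then \eqref{euler} has a classical solution for all $t\ge1$, real analytic in $X$ up to the boundary. There are parametrizations $\Psi$ of $t^{-1}\Omega(t)$ and $\Psi^*$ of $t^{-1}A(t)\B$ by $\B$ such that, for all $t\ge1$,
\begin{equation}\label{drop-est}
\|\Psi-\Psi^*\|_{C^1}+t\|v\circ\Psi-v^*\circ\Psi^*\|_{C^1}+t^{-1}\sup_{\Omega(t)}|\curl u-\curl u^*|\le C\delta .
\end{equation}
The drop $\Omega(t)$ has thickness $O(t^{-2})$, and $t^{-1}\Omega(t)$ converges to an embedded analytic disc.
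\end{theorem}

\begin{remark}
The vorticity of the affine motion is $A(t)A(1)^{-1}\curl u^*(1)$. It grows linearly unless $A(1)^{-1}\curl u^*(1)\in\ker A_\infty$. When it grows, \eqref{drop-est} shows that all nearby solutions have unbounded vortex stretching as well. No sign condition on the pressure is assumed in Theorem \ref{thm-drop}.
\end{remark}

\begin{remark}
We do not prove stability of the ellipsoids in Sobolev spaces, and we do not treat affine motions whose limit $A_\infty$ has rank one. The absence of surface tension is essential: the area of our solutions grows like $t^2$, which conservation of energy would otherwise forbid.
\end{remark}

\subsection{Idea of the proof}

Our starting point is the scheme used by Yang \cite{Yang} for jets without symmetry, which builds on \cite{Ali,AM,ABZ}. One straightens the liquid around a curved reference surface and keeps track of the Jacobian weight. One then passes to Alinhac's good unknown and symmetrizes the resulting system. All estimates are tame, that is, linear in the highest norm. The new difficulty is that the two sides of the liquid approach each other, so the estimates must be uniform in the thickness $\mu$.

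\subsubsection{Good unknown and symmetrization}
We form the good unknown with vector fields, as in \cite{MR}, instead of paraproducts. Elliptic estimates are written with the scaled gradient of shallow water theory \cite{AL}. Since $\mu h$ is the difference of the two boundary graphs, their regularity controls $h$ only with a loss $\mu^{-1}$. We avoid this loss by estimating $h$ from the conservation of mass, at one order less than the other unknowns. The symmetrized energy of order $N$ then grows at most like $e^{2\lambda s}$, with $\lambda$ \emph{independent of $N$}.

\subsubsection{Global existence for shells}
At low order the pressure force is $O(e^{-3s})$, so the liquid is almost in free flight and $v=O(e^{-s})$. Interpolation with the slowly growing high norm closes the argument when $N$ is large. The use of two levels of regularity follows \cite{GT}.

\subsubsection{Drops}
At the rim of a flattening ellipsoid the curvature is of order $\mu^{-2}$. As \cite{Yang} does for the axis of a jet, we choose coordinates that stay regular there. They map vertical segments of $\B$ to vertical segments and move with the mean velocity of each segment. Next we use the classical fact that the Dirichlet problem in an ellipsoid preserves polynomials \cite{KS}. In a norm graded by the degree, any operator that is bounded on $L^2$ and preserves the degree is bounded. The basic energy estimate therefore controls the pressure in an algebra of analytic functions, uniformly in $\mu$. In the time $1-1/t$, the global problem becomes one of Cauchy--Kovalevskaya type \cite{Nis} on a bounded interval.

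\subsection{Plan of the paper}
Section \ref{sec-pre} contains the change of coordinates for shells and the elliptic estimates. The equations for the good unknown are derived in Section \ref{sec-good} and symmetrized in Section \ref{sec-sym}. Theorem \ref{thm-shell} and Corollary \ref{cor-sphere} are proved in Section \ref{sec-shell}. Theorem \ref{thm-drop} is proved in Section \ref{sec-drop}, with the function spaces of Appendix \ref{app}.

\subsection{Notations and conventions}

- Repeated indices are summed, and $Zf=(Z_1f,Z_2f,Z_3f)$.

- A function on the liquid is identified with its pull-back by $\Psi$. The operators $\nabla$, $\diver$, $\Delta$ and $\partial_k$ in Sections \ref{sec-pre}--\ref{sec-shell} refer to the Cartesian variable $y$. From now on $\partial_s$ is taken at fixed $(x,z)$.

- In these sections $C$ depends only on $M$, and $C_N$ only on $M$ and $N$.

- We use the Moser inequalities on $M$, for each fixed $z$. If $|\beta_1|+\dots+|\beta_m|\le k$, then
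\begin{equation}\label{moser}
\Big\|\prod_iZ^{\beta_i}f_i\Big\|_0\le C_k\sum_i\|f_i\|_k\prod_{j\ne i}|f_j|_0 .
\end{equation}
If $\Phi$ is smooth and $f$ takes values in a fixed compact set, then $\|\Phi(x,f)\|_k\le C_k(1+\|f\|_k)$.

\section{Preliminaries}\label{sec-pre}

In Sections \ref{sec-pre}--\ref{sec-sym}, $(v,p)$ is a smooth irrotational solution of \eqref{ss} on an interval $[0,s_1]$. Its domain is a shell with parameters $(\eta,h,\mu)$, where $\mu=\mu_0e^{-3s}$. We assume
\begin{equation}\label{H}\tag{H}
\mu_0\le\eps,\qquad \|\eta\|_{12}+\|h-1\|_{12}+e^{s/2}\|v\|_{12}\le\eps\quad\text{on }[0,s_1],
\end{equation}
with $\eps$ small. No constant depends on $\eps$, $\mu_0$ or $s_1$.

\subsection{Change of coordinate}

The fields $Z_i$ are rotated gradients, hence divergence free on $M$, and $\sum Z_i\otimes Z_i$ is the identity of $TM$. Let $(x(y),q(y))=\Theta^{-1}(y)$, and define vectors $\bt_i$ by $\bt_i\cdot\xi=Z_i\cdot dx(\xi)$. Both $\bt_i$ and $\nabla q$ are smooth functions of $(x,\zeta)$. With $\bn=\nabla q-\bt_iZ_i\zeta$, the chain rule gives
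\begin{equation}\label{grad}
\nabla=\bt_iZ_i+\frac{\bn}{\mu h}\partial_z,\qquad dy=\mu h\,dz\,dS,
\end{equation}
and
\begin{equation}\label{geom}
Z_i\Psi\cdot\bn=0,\qquad \Theta_q\cdot\bn=1,\qquad \partial_z\Psi=\mu h\Theta_q .
\end{equation}
The outward vector area element of the boundary is $\bn\,dS$ at $z=1$ and $-\bn\,dS$ at $z=0$. The material derivative is
\[
D_s=\partial_s+V+w\partial_z,\qquad V=V^iZ_i,\quad V^i=v\cdot\bt_i,\quad \mu hw=v\cdot\bn-\partial_s\zeta .
\]
The kinematic condition says that $w=0$ at $z=0,1$. Since $\partial_s\mu=-3\mu$, the condition $\diver v=-3$ becomes
\begin{equation}\label{mass}
\partial_sh+Z_i(hV^i)+h\partial_zw=0 .
\end{equation}
Writing $\bar V=\int_0^1V\,dz$, we obtain
\begin{equation}\label{kin}
\partial_s\eta=v\cdot\bn|_{z=0},\qquad \partial_sh+Z_i(h\bar V^i)=0,\qquad hw=-\int_0^zZ_i\big(h(V^i-\bar V^i)\big)dz'.
\end{equation}
By \eqref{grad}, the equations $\diver v=-3$ and $\curl v=0$ determine the transverse derivative:
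\begin{equation}\label{dz}
\frac{\partial_zv}{\mu h}=\frac{-(3+\bt_i\cdot Z_iv)\,\bn+\bn\times(\bt_i\times Z_iv)}{|\bn|^2}.
\end{equation}
Thus $\nabla v$ and $F$ are smooth functions of $(x,\zeta,Z\zeta,Zv)$, in which $\mu$ and $h$ do not appear. When the last three arguments vanish, $\nabla v=-3\nu\otimes\nu$ and $F=6$. This is the only place where irrotationality is used.

\begin{lemma}\label{lem-low}
Under \eqref{H},
\[
|\zeta|_{10}+|h-1|_{10}+|v|_9+|\nabla v+3\nu\otimes\nu|_8\le C\eps,\qquad |\partial_zv|_8+|\partial_zV|_8+|w|_7\le C\mu .
\]
\end{lemma}
\begin{proof}
The bounds on $\zeta$ and $h$ follow from Sobolev embedding on $M$. The right side of \eqref{dz} is affine in $Zv$, with coefficients bounded in $H^{11}(M)$ for each $z$. Hence $\|\partial_zv\|_{11}\le C\mu$, and
\begin{equation}\label{trace}
\sup_z\|v\|_{H^{11}(M)}\le C(\|v\|_{11}+\mu).
\end{equation}
This bounds $|v|_9$. The other estimates follow from \eqref{dz}, $\partial_z\zeta=\mu h$ and \eqref{kin}.
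\end{proof}

\subsection{Elliptic regularity}

Let $\cD=(\mu Z_1,\mu Z_2,\mu Z_3,\partial_z)$. By \eqref{grad}, $\mu\nabla=\bC\cD$, where $\bC$ has the columns $\bt_1,\bt_2,\bt_3,\bn/h$. Put $\bP=h\bC^T\bC$ and $p=\mu^2\pi$. Then \eqref{poisson} reads
\begin{equation}\label{pi}
-\cD\cdot(\bP\cD\pi)=hF,\qquad \pi|_{z=0,1}=0 .
\end{equation}
The matrix $\bP$ is a smooth function of $(x,\zeta,Z\zeta,h)$. It satisfies $|\bP|_9\le C$, $|\partial_z\bP|_8\le C\mu$, and $\bP\cD f\cdot\cD f\ge C^{-1}|\cD f|^2$ for every $f$.

\begin{lemma}\label{lem-ell}
If $-\cD\cdot(\bP\cD f)=G+\cD\cdot G'$ and $f|_{z=0,1}=0$, then for all $k\ge0$
\[
\|\cD f\|_k\le C_k\big(\|G\|_k+\|G'\|_k+\|\bP\|_k|\cD f|_0\big).
\]
The last term can be omitted if $k\le9$, or if $|\bP|_k\le C_k$.
\end{lemma}
\begin{proof}
For $k=0$, test the equation with $f$ and use $\|f\|_0\le\|\partial_zf\|_0$. For $k\ge1$, apply $Z^\alpha$ with $|\alpha|\le k$ and test with $Z^\alpha f$. The bracket $[Z_i,Z_j]$ is a combination of the $Z_l$ with smooth coefficients. Hence the commutator of $Z^\alpha$ with a component of $\cD$ is a combination of operators $Z^\beta\cD$, or equally of operators $\cD Z^\beta$, with $|\beta|<k$. Integrating by parts, we get
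\[
\|\cD f\|_k\le C_k\Big(\|G\|_k+\|G'\|_k+\|\cD f\|_{k-1}+\sum_{|\alpha|\le k}\|[Z^\alpha,\bP]\cD f\|_0\Big).
\]
The sum is at most $C_k|\bP|_k\|\cD f\|_{k-1}$. By \eqref{moser} it is also at most $C_k(\|\cD f\|_{k-1}+\|\bP\|_k|\cD f|_0)$. Induction on $k$ gives both statements.
\end{proof}

Define the normalized Taylor coefficient by $\fa=\partial_z\pi/h$ at $z=0$ and $\fa=-\partial_z\pi/h$ at $z=1$.

\begin{proposition}\label{prop-taylor}
Under \eqref{H}, we have $|\cD\pi|_5\le C$ and $|\nabla p|_5\le C\mu$. On both boundaries,
\[
|\fa-3|\le C\eps,\qquad |D_s\fa|+|D_s\bn|\le C .
\]
\end{proposition}
\begin{proof}
Lemma \ref{lem-ell} gives $\|\cD\pi\|_8\le C$. Equation \eqref{pi} can be written as
\begin{equation}\label{pizz}
h^{-1}|\bn|^2\partial_z^2\pi=-hF+\mu\mathcal R,
\end{equation}
where $\mathcal R$ is a combination of $\cD\pi$ and $Z\cD\pi$ with coefficients bounded in $|\cdot|_8$. Also $\partial_z(\mu Z\pi)=\mu Z\partial_z\pi$. Thus $\|\partial_z\cD\pi\|_7\le C$, so $|\cD\pi|_5\le C$, and $\nabla p=\mu\bC\cD\pi$ is bounded as claimed. Now \eqref{pizz} gives $\partial_z^2\pi=-6+O(\eps)$ pointwise. Since $\pi$ vanishes at $z=0,1$, we find $\fa=3+O(\eps)$.

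From \eqref{kin} and \eqref{ss}, $|\partial_s\eta|_8+|\partial_sh|_8+|\partial_sv|_4\le C$. This bounds $D_s\bn$, and also $\partial_s\bP$, $\partial_z\partial_s\bP$ and $\partial_s(hF)$ in $|\cdot|_3$. Differentiate \eqref{pi} in $s$, noting that $\partial_s(\mu Z)=-3\mu Z$. Then $\partial_s\pi$ solves an equation as in Lemma \ref{lem-ell}, with $\|G\|_3+\|G'\|_3\le C$. Hence $\|\cD\partial_s\pi\|_3\le C$. The $s$-derivative of \eqref{pizz} gives $\|\partial_z^2\partial_s\pi\|_2\le C$. Therefore $|\partial_z\partial_s\pi|_0\le C$, and $D_s\fa$ is bounded.
\end{proof}

\section{The good unknown}\label{sec-good}

We now differentiate the system $N$ times, with $N\ge14$. Let $\eta_-=\eta$ and $\eta_+=\eta+\mu h$, so that $\zeta=(1-z)\eta_-+z\eta_+$. The highest norm is
\[
\cX=1+\|v\|_N+\|\eta_+\|_N+\|\eta_-\|_N+\|h\|_{N-1}.
\]
A function on $\cS$, or on a slice $\{z=\text{const}\}$, is called \emph{negligible} if its $L^2$ norm there is at most $C_N(1+\eps^{1/N}\cX)$. The aim of this section is to show that every error whose coefficient depends on $N$ is negligible or comes with a factor $\mu$.

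\subsection{Tame estimates}

\begin{lemma}\label{lem-tame}
Under \eqref{H},
\begin{gather}
\|\nabla v\|_{N-1}+\|V\|_N+\|w\|_{N-1}+\|h\Theta_q\|_{N-1}+\sup_z\|\Psi\|_{H^N(M)}\le C_N\cX,\label{t1}\\
\|\nabla p\|_{N-1}+\|p\|_N\le C_N\mu\cX,\label{t2}\\
\sup_z\big(\|v\|_{H^{N-1}(M)}+\|V\|_{H^{N-1}(M)}+\|\zeta\|_{H^{N-1}(M)}\big)\le C_N\eps^{1/N}\cX.\label{t3}
\end{gather}
\end{lemma}
\begin{proof}
Except for $w$, \eqref{t1} follows from the Moser inequalities and \eqref{dz}. For $w$ we use \eqref{kin} and
\[
\|h(V-\bar V)\|_N\le C_N\big(\|V\|_N+\|h\|_N|V-\bar V|_0\big)\le C_N(\cX+\mu\|h\|_N)\le C_N\cX,
\]
where the last step uses $\mu h=\eta_+-\eta_-$.

Next, $\|\bP\|_{N-1}+\|hF\|_{N-1}\le C_N\cX$, so Lemma \ref{lem-ell} gives $\|\cD\pi\|_{N-1}\le C_N\cX$. Since $\nabla p=\mu\bC\cD\pi$ and $Zp=\mu(\mu Z\pi)$, we get \eqref{t2}.

Interpolation between $L^2$ and $H^N$ gives $\|v\|_{N-1}+\|\eta_\pm\|_{N-1}\le C_N\eps^{1/N}\cX$. By \eqref{dz}, $\|\partial_zv\|_{N-1}\le C_N\mu\cX$. This proves \eqref{t3} for $v$ and $\zeta$, and the bound for $V=v\cdot\bt_iZ_i$ follows from \eqref{moser}.
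\end{proof}

\subsection{Equations for the good unknown}

Fix a word $\alpha$ of length $N$, and put
\[
W=Z^\alpha\Psi,\qquad f_\alpha=Z^\alpha f-W\cdot\nabla f .
\]

\begin{proposition}\label{prop-good}
Under \eqref{H}, we have in $\cS$
\begin{equation}\label{good-int}
D_sv_\alpha+v_\alpha+v_\alpha\cdot\nabla v+\nabla p_\alpha=R_1,\qquad \|\diver v_\alpha\|_0\le C_N\cX,\qquad\|p_\alpha\|_0\le C_N\mu\cX,
\end{equation}
with $R_1$ negligible. At $z=0$ and $z=1$,
\begin{equation}\label{good-bdy}
D_s(W\cdot\bn)=v_\alpha\cdot\bn+(W\cdot\nabla v)\cdot\bn+W\cdot D_s\bn+R_2,
\end{equation}
with $R_2$ negligible. On each slice, $W-\Theta_qZ^\alpha\zeta$ and $W\cdot\bn-Z^\alpha\zeta$ are negligible.
\end{proposition}

\begin{proof}
\emph{Step 1: commutation.} At fixed $s$ we have $df=\partial_kf\,d\Psi^k$ on $\cS$. In space-time there is one more term, a multiple of $ds$. Lie derivatives along the $Z_i$ commute with $d$ and annihilate $ds$. Apply them according to $\alpha$, evaluate the result on $\nabla$ and on $D_s$, and use $D_s\Psi=v$. This gives
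\begin{align*}
(\nabla f)_\alpha&=\nabla f_\alpha-\sum{}'\,Z^\gamma\partial_kf\ \nabla Z^\beta\Psi^k,\\
(D_sf)_\alpha&=D_sf_\alpha+v_\alpha\cdot\nabla f+\sum{}'\,[Z^\beta,D_s]\Psi\cdot Z^\gamma\nabla f,
\end{align*}
where $\sum'$ runs over the splittings of $\alpha$ into two nonempty complementary subwords $\beta,\gamma$. Applied to \eqref{ss}, these identities give the equation in \eqref{good-int}, with
\[
R_1=\sum{}'\,Z^\gamma\partial_kp\,\nabla Z^\beta\Psi^k-\sum{}'\,[Z^\beta,D_s]\Psi\cdot Z^\gamma\nabla v,\qquad
\diver v_\alpha=\sum{}'\,Z^\gamma\partial_kv\cdot\nabla Z^\beta\Psi^k.
\]

\emph{Step 2: terms containing $\nabla Z^\beta\Psi$.} Let $\Xi=(Z\Psi,h\Theta_q)$. By \eqref{grad} and \eqref{geom},
\[
|\nabla Z^\beta\Psi|\le C_N\sum_{|\beta'|\le|\beta|}|Z^{\beta'}\Xi| .
\]
Since $|\beta|,|\gamma|\le N-1$, \eqref{moser} gives
\[
\|Z^\gamma\partial_kf\,\nabla Z^\beta\Psi^k\|_0\le C_N\big(|\Xi|_1\|\nabla f\|_{N-1}+\|\Xi\|_{N-1}|\nabla f|_1\big).
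\]
This is at most $C_N\cX$ for $f=v$, and at most $C_N\mu\cX$ for $f=p$. The bound on $p_\alpha$ follows from \eqref{t1}, \eqref{t2} and $|\nabla p|_0\le C\mu$.

\emph{Step 3: transport terms.} We have $[Z^\beta,D_s]\Psi=[Z^\beta,V]\Psi+\mu[Z^\beta,w](h\Theta_q)$. The second part contributes $\mu$ times products of derivatives of $Zw$, $h\Theta_q$ and $Z\nabla v$, of total order $N-2$. These are $O(\mu\cX)$ by \eqref{moser} and \eqref{t1}.

The first part contributes, up to smooth coefficients, products $Z^{\beta'}V\,Z^{\beta''}Z\Psi\,Z^\gamma\nabla v$ with $|\beta'|+|\beta''|\le|\beta|$ and $|\beta''|<|\beta|$. If $\beta'$ is empty, such a product has norm at most $C_N|V|_0\cX$. Otherwise it consists of derivatives of $ZV$, $Z\Psi$ and $Z\nabla v$ of total order at most $N-2$, and its norm is at most $C_N(\|V\|_{N-1}+|V|_1\cX)$. Both are negligible, by \eqref{t3} and $|V|_1\le C\eps$.

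\emph{Step 4: the boundary.} There $D_s=\partial_s+V$, and $D_sW=Z^\alpha v-[Z^\alpha,V]\Psi$. The commutator is the sum of $(Z^\alpha V^i)Z_i\Psi$, which is orthogonal to $\bn$, and of products $Z^\beta V\,Z^\gamma Z\Psi$ with $|\beta|,|\gamma|\le N-1$ and $|\beta|+|\gamma|\le N$. In $L^2(M)$ these products are bounded by $C_N(|V|_1\|\Psi\|_{H^N}+\|V\|_{H^{N-1}})$, which is negligible by \eqref{t3}. Since $Z^\alpha v=v_\alpha+W\cdot\nabla v$, we obtain \eqref{good-bdy}.

Finally, the chain rule and \eqref{moser} bound $W-\Theta_qZ^\alpha\zeta$ by $C_N(1+\|\zeta\|_{H^{N-1}})$ on each slice. The last assertion follows from $\Theta_q\cdot\bn=1$.
\end{proof}

\section{Symmetrization of the system}\label{sec-sym}

The terms $\nabla p_\alpha$ in \eqref{good-int} and $v_\alpha\cdot\bn$ in \eqref{good-bdy} are not controlled by $\cX$. They cancel if we use the weight $h$ in the interior and the weight $\fa$ on the boundary.

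\begin{proposition}\label{prop-energy}
There is $\lambda>0$, depending only on $M$, with the following property. For each $N\ge14$ there is $\eps_N>0$ such that, if \eqref{H} holds with $\eps\le\eps_N$, then
\[
\cX(s)\le C_N\,\cX(0)\,e^{\lambda s}\qquad\text{on }[0,s_1].
\]
\end{proposition}

\begin{proof}
For $|\alpha|=N$, define
\[
E_\alpha=\int_\cS|v_\alpha|^2h\,dz\,dS+\sum_{z=0,1}\int_M\fa\,(W\cdot\bn)^2\,dS .
\]
By \eqref{mass}, $\frac d{ds}\int_\cS fh=\int_\cS(D_sf)h$ for any $f$. On the boundary, $p_\alpha=-W\cdot\nabla p$, which equals $\mu\fa\,W\cdot\bn$ at $z=1$ and $-\mu\fa\,W\cdot\bn$ at $z=0$. The divergence theorem in the shell, divided by $\mu$, gives
\[
\int_\cS v_\alpha\cdot\nabla p_\alpha\,h=\sum_{z=0,1}\int_M\fa\,(W\cdot\bn)(v_\alpha\cdot\bn)-\int_\cS p_\alpha\diver v_\alpha\,h .
\]
The boundary integral cancels the contribution of $v_\alpha\cdot\bn$ in \eqref{good-bdy}. Therefore
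\begin{align*}
\frac12\frac{dE_\alpha}{ds}={}&\int_\cS\Big(v_\alpha\cdot(R_1-v_\alpha-v_\alpha\cdot\nabla v)+p_\alpha\diver v_\alpha\Big)h
+\frac12\sum_{z=0,1}\int_M(D_s\fa+\fa Z_iV^i)(W\cdot\bn)^2\\
&+\sum_{z=0,1}\int_M\fa\,(W\cdot\bn)\big((W\cdot\nabla v)\cdot\bn+W\cdot D_s\bn+R_2\big).
\end{align*}
By Lemma \ref{lem-low} and Proposition \ref{prop-taylor}, the coefficients $\nabla v$, $ZV$, $\fa^{\pm1}$, $D_s\fa$ and $D_s\bn$ are bounded independently of $N$. By Proposition \ref{prop-good}, $|W|\le C|W\cdot\bn|$ up to a negligible function, and $\|p_\alpha\|_0\|\diver v_\alpha\|_0\le C_N\eps\cX^2$. Summing over $\alpha$, we find that $E=\sum E_\alpha$ satisfies
\begin{equation}\label{dE}
E'\le CE+C_N(1+\eps^{1/N}\cX^2),
\end{equation}
with $C$ independent of $N$.

The last assertion of Proposition \ref{prop-good}, the identity $Z^\alpha v=v_\alpha+W\cdot\nabla v$ and \eqref{t3} give
\begin{equation}\label{equiv}
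E\le C_N\cX^2,\qquad \|v\|_N^2+\|\eta_\pm\|_N^2\le C_N(1+E+\eps^{1/N}\cX^2).
\end{equation}
For the thickness we use the transport equation in \eqref{kin}. The usual commutator estimate yields
\[
\frac d{ds}\|h\|_{H^{N-1}}^2\le C_N|\bar V|_1\|h\|_{H^{N-1}}^2+C_N\|\bar V\|_N\|h\|_{H^{N-1}} .
\]
Here $|\bar V|_1\le C\eps$ and $\|\bar V\|_N\le C_N(1+\|v\|_N+\|\eta_+\|_N+\|\eta_-\|_N)$. So, for small $\eps$ and some $K_N\ge1$,
\begin{equation}\label{dh}
\frac d{ds}\|h\|_{H^{N-1}}^2\le\|h\|_{H^{N-1}}^2+K_N(1+E+\eps^{1/N}\cX^2).
\end{equation}
Let $\mathcal E=1+E+K_N^{-1}\|h\|^2_{H^{N-1}}$. By \eqref{equiv}, $C_N^{-1}\cX^2\le\mathcal E\le C_N\cX^2$ when $\eps\le\eps_N$. Adding \eqref{dE} and \eqref{dh}, and decreasing $\eps_N$, we get $\mathcal E'\le(C+3)\mathcal E+C_N$. The result follows with $2\lambda=C+3$.
\end{proof}

\section{Cauchy problem for shells}\label{sec-shell}

We combine the estimates above with the following local theory.

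\begin{theorem}[Ifrim--Pineau--Tataru--Taylor \cite{IPTT}]\label{thm-local}
Consider smooth data for \eqref{euler} on a bounded connected domain, for which the inward normal derivative of $P$ (the Taylor coefficient) is positive on the boundary. There is a unique smooth solution for a short time, and it depends continuously on the data in $H^r$ for each $r>5/2$. It continues past a finite time $T$ if, before $T$, the Taylor coefficient has a positive lower bound, the boundary stays uniformly away from self-intersection, and the $C^1$ norm of $u$ and the $C^2$ norm of the boundary are bounded.
\end{theorem}

\subsection{Proof of Theorem \ref{thm-shell}}

Let $\lambda$ be given by Proposition \ref{prop-energy}. Choose $N$ so large that $\vartheta=13/(N-1)$ satisfies $\vartheta(1+3\lambda)\le1/2$. Then fix $\eps=\eps_N$, and take $\delta_0$ much smaller than $\eps$.

At $s=0$, Proposition \ref{prop-taylor} gives the Taylor condition; this part of its proof does not involve time derivatives. So there is a local solution, and it remains irrotational. Let $[0,s_1]$ be an interval on which \eqref{H} holds. As $\cX(0)\le C_N$, we have $\cX\le C_Ne^{\lambda s}$ there.

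Along particle paths, $D_s(e^sv)=-e^s\nabla p$, and $|\nabla p|\le C\mu_0e^{-3s}$. By \eqref{trace}, $|v(0)|_0\le C\delta$. Hence
\begin{equation}\label{decay}
|v|_0\le C\delta e^{-s}.
\end{equation}
Interpolating between $L^2(M)$ and $H^{N-1}(M)$, and using \eqref{t3}, we obtain
\[
\sup_z\|v\|_{H^{13}(M)}\le C_N(\delta e^{-s})^{1-\vartheta}e^{\vartheta\lambda s},\qquad \|\eta_\pm\|_{13}+\|h\|_{13}\le C_Ne^{\vartheta\lambda s}.
\]
Insert these bounds in the first two equations of \eqref{kin}. Each right side is linear in $v$, and its estimate involves at most two of the growing factors. Therefore
\[
\|v\|_{12}+\|\partial_s\eta\|_{12}+\|\partial_sh\|_{12}\le C_N\delta^{1-\vartheta}e^{-s+\vartheta(1+3\lambda)s}\le C_N\delta^{1/2}e^{-s/2}.
\]
After integration,
\[
\|\eta\|_{12}+\|h-1\|_{12}+e^{s/2}\|v\|_{12}\le C_N\delta^{1/2}\le\eps/2 .
\]
By continuity, \eqref{H} holds as long as the smooth solution exists.

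On any bounded time interval, the two boundaries are then graphs bounded in $C^{10}$, at a distance at least $\mu/C$ from each other. The gradient of $v$ is bounded, and the Taylor coefficient of $p$ is at least $\mu/C$. By Theorem \ref{thm-local} the solution is global. The stated bounds follow from \eqref{decay} and $\nabla_XP=t^{-1}\nabla p$. The functions $\eta$ and $h$ converge because their $s$-derivatives are integrable. \qed

\subsection{Admissible data and spherical shells}\label{sec-examples}

For any $M$, take $\eta_0=0$ and $h_0=1$. Let $u_0=y+\nabla\Phi$, where $\Delta\Phi=-3$ in the shell and $\Phi=0$ on its boundary. The matrix $\bP$ is bounded in every $|\cdot|_k$, uniformly in $\mu_0$. Lemma \ref{lem-ell}, applied to $\mu_0^{-2}\Phi$, gives $\|\nabla\Phi\|_N\le C_N\mu_0$. So \eqref{small} holds when $\mu_0$ is small.

\begin{proof}[Proof of Corollary \ref{cor-sphere}]
The radial solution is $u=c(t)X/|X|^3$. The volume $R_+^3-R_-^3$ and the energy $c^2(R_-^{-1}-R_+^{-1})$ are constant. Hence $\dot R_-=cR_-^{-2}$ is bounded above, and bounded below by a positive multiple of $R_-^{-3/2}$. So the solution is global and $R_-\to\infty$. Its Taylor coefficient is positive by Hopf's lemma.

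At a late time $t_0$, rescale space and time so that $R_-=\dot R_-=1$, and translate $t_0$ to $1$. We obtain the shell with parameters $(0,1,\mu_0)$ around the unit sphere, with $u_0=y/|y|^3$. The left side of \eqref{small} is $O(\mu_0)$, and $\mu_0\to0$ as $t_0\to\infty$. Fix $t_0$ such that \eqref{small} holds. By continuous dependence, nearby data give solutions that exist up to $t_0$ and also satisfy \eqref{small} at that time.
\end{proof}

\section{Cauchy problem for drops}\label{sec-drop}

This section proves Theorem \ref{thm-drop} and is independent of Sections \ref{sec-pre}--\ref{sec-shell}. Constants may depend on the affine motion. After a rotation, the range of $A_\infty$ is horizontal. We write $v=(v',v_3)$ and
\[
\tau=1/t,\qquad \theta=1-\tau\in[0,1),\qquad \mu=\tau^3,\qquad v=\tau\hat v,
\]
so that $\partial_s=\tau\partial_\theta$.

\subsection{Change of coordinate}

Points of $\B$ are written $(x,z)\in\R^2\times\R$, and $\partial_i=\partial_{x_i}$ for $i=1,2$. With $\ell=\sqrt{1-|x|^2}$, put
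\[
\overline f=\frac1{2\ell}\int_{-\ell}^{\ell}f\,dz,\qquad \mathcal Jf=\int_{-\ell}^z(f-\overline f)\,dz' .
\]
We look for $t^{-1}\Omega(t)=\Psi(\B)$, with
\begin{equation}\label{fold}
\Psi(x,z)=(\chi(x),\zeta),\qquad \zeta=\eta(x)+\mu h(x)z,\qquad h=\frac{m}{\det D\chi}.
\end{equation}
The function $m=m(x)>0$ is independent of time and is fixed by the data. The Jacobian of $\Psi$ is $\mu m$. Let $\bt_i$ be the $i$-th row of $(D\chi)^{-1}$, viewed as a horizontal vector, and let $\bn=e_3-\bt_i\partial_i\zeta$. Then
\[
\nabla=\bt_i\partial_i+\frac\bn{\mu h}\partial_z=\mu^{-1}\bC\cD,\qquad \cD=(\mu\partial_1,\mu\partial_2,\partial_z),\qquad \bC=(\bt_1,\bt_2,\bn/h).
\]
Expanding the square gives
\begin{equation}\label{trsq}
\tr\big((\nabla v)^2\big)=(\bt_i\cdot\partial_jv)(\bt_j\cdot\partial_iv)+(\diver v-\bt_i\cdot\partial_iv)^2+\frac{2(\bn\cdot\partial_iv)(\bt_i\cdot\partial_zv)}{\mu h}.
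\end{equation}
Substitute $\diver v=-3$ and put $p=\mu\tau^2\pi$, $\bP=m\bC^T\bC$. Then \eqref{poisson} becomes
\begin{equation}\label{pi2}
-\cD\cdot(\bP\cD\pi)=G\quad\text{in }\B,\qquad\pi=0\quad\text{on }\partial\B,
\end{equation}
where
\[
\frac Gm=6\tau+6\tau^2\,\bt_i\cdot\partial_i\hat v+\tau^3\big[(\bt_i\cdot\partial_j\hat v)(\bt_j\cdot\partial_i\hat v)+(\bt_i\cdot\partial_i\hat v)^2\big]+\frac2h(\bn\cdot\partial_i\hat v)(\bt_i\cdot\partial_z\hat v).
\]
No negative power of $\tau$ is left. We define the velocity $b=(b',b_3)$ relative to the coordinates by
\begin{equation}\label{b}
b'=(D\chi)^{-1}(\hat v'-\overline{\hat v'}),\qquad b_3=-m^{-1}\diver_x(m\mathcal Jb').
\end{equation}
Since $\overline{b'}=0$, we have $mb=(\partial_z\beta,-\diver_x\beta)$ with $\beta=m\mathcal Jb'$, and $\beta$ vanishes on $\partial\B$. Hence $\diver_{x,z}(mb)=0$, and $b$ is tangent to $\partial\B$. The system to be solved for $U=(\chi,\eta,\hat v)$ is
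\begin{equation}\label{sys}
\partial_\theta\chi=\overline{\hat v'},\qquad
\partial_\theta\eta=\overline{\hat v_3-b\cdot\nabla_{x,z}\zeta},\qquad
\partial_\theta\hat v=-b\cdot\nabla_{x,z}\hat v-\bC\cD\pi,
\end{equation}
with $\pi$ given by \eqref{pi2}. We abbreviate it as $\partial_\theta U=\cF(U,m)$.

\begin{lemma}\label{lem-affine}
The affine motion gives a solution $U^*$ of \eqref{sys} with $m=1$. This solution is linear in $(x,z)$, and its coefficients and $(D\chi^*)^{-1}$ are bounded for $\theta\in[0,1)$.
\end{lemma}
\begin{proof}
We first show that $Y=A-t\dot A$ is bounded. Since $\dot A$ and $A/t$ both tend to $A_\infty$, we have $Y=o(t)$, and $|A^{-1}|=|\cof A|$ is comparable to $t^2$. Write $t\dot AA^{-1}=I-YA^{-1}$. This matrix is trace free, so
\[
t^2\tr\big((\dot AA^{-1})^2\big)=6-2\tr\cof(YA^{-1})=6-2\tr\big((\cof Y)A^T\big)=O(1+t|Y|^2).
\]
By \eqref{affine}, $|\dot Y|=t|\ddot A|\le Ct^{-2}(1+|Y|)^2$. Thus $(1+|Y|)^{-1}$ converges at the rate $O(1/t)$. A zero limit would contradict $Y=o(t)$, so $Y$ is bounded.

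Choose a smooth $O(t)\in SO(3)$ whose third row is orthogonal to the first two rows of $A(t)$. Then $\Psi^*=t^{-1}AO^T$ has the form \eqref{fold} with $m=1$, after a choice of orientation. The matrix $D\chi^*(D\chi^*)^T$ is the Gram matrix of the first two rows of $A/t$. It is uniformly positive because $A_\infty$ has rank two. Also $\hat v^*=-YO^T(x,z)$ is bounded.

Particles move in $\B$ with the skew-symmetric linear field $(\partial_\theta O)O^T(x,z)$. Composing $O$ with a time-dependent rotation about the $z$-axis, we may assume that this field is $(kz,-k\cdot x)$ for some $k(\theta)\in\R^2$. Its horizontal part has zero mean, so the first equation of \eqref{sys} and the first formula of \eqref{b} hold. Since $\mathcal J(kz)=k(|x|^2+z^2-1)/2$, so does the second formula of \eqref{b}. The second equation of \eqref{sys} is the mean of the vertical component of $D_s\Psi^*=v^*$. The third is \eqref{ss}.
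\end{proof}

\subsection{The initial data}

\begin{lemma}\label{lem-data}
Let $R\ge8$ and let $\delta$ be small. The domain $\Omega(1)$ of Theorem \ref{thm-drop} has the form \eqref{fold}. The corresponding functions $U_0-U^*(0)$ and $m-1$ are holomorphic and $O(\delta)$ on the complex ball of radius $R/8$.
\end{lemma}
\begin{proof}
Composing $g$ and $f$ with a rotation, we may assume that $A(1)=\Psi^*(1)$. We seek a map
\[
\Lambda(x,z)=\big((1+e)x,\ o+(1+e)z\big),\qquad e=e(x),\quad o=o(x),
\]
such that $\Lambda\cdot\Lambda=1+g(\Lambda)$ when $z^2=1-x\cdot x$. For such $z$, write $g(\Lambda)=g_0+zg_1$, where $g_0$ and $g_1$ are even in $z$. They are thus holomorphic in $(x,e,o)$ for $|x|<R/4$ and small $(e,o)$, and they are $O(\delta)$ by Cauchy's estimates. The condition becomes
\[
(1+e)^2+o^2=1+g_0,\qquad 2o(1+e)=g_1 .
\]
By the contraction principle it has a holomorphic solution $(e,o)=O(\delta)$, real for real $x$. The map $\Lambda$ is $C^1$-close to the identity, so it sends $\B$ onto $A(1)^{-1}\Omega(1)$. Then $\Psi_0=\Psi^*(1)\Lambda$ has the form \eqref{fold}. We take $\hat v_0=u_0\circ\Psi_0-\Psi_0$.
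\end{proof}

\subsection{Construction of the solution}

We use the algebras $\cA_\sigma$ of Appendix \ref{app}, on the interval $[0,1)$ and with a weight $\rho(\theta)\ge1$. Let
\[
\mathbf X=\cA_6\times\cA_5\times\cA_5^3,\qquad \mathbf Y=\cA_5\times\cA_4\times\cA_4^3 ,
\]
where the first factor is $\R^2$-valued and the first two factors consist of functions independent of $z$. The mean $f\mapsto\overline f$ is an orthogonal projection that preserves each space $\cP_n$ of polynomials of degree at most $n$. So it commutes with the projections $\Pi_n$ of the appendix, which therefore act on $\mathbf X$ and $\mathbf Y$.

\begin{proposition}\label{prop-F}
For each weight, $\cF$ is analytic from a neighborhood of $(U^*,1)$ in $\mathbf X\times\cA_5$ to $\mathbf Y$. There is a constant $C_*$ such that $\mathcal L=D_U\cF(U^*,1)$ satisfies
\[
\|\mathcal L\|_{\mathbf X\to\mathbf Y}\le C_*\qquad\text{for every weight }\rho\ge2 .
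\]
\end{proposition}
\begin{proof}
By Lemmas \ref{lem-alg} and \ref{lem-op}, $D\chi$, its inverse, $h^{\pm1}$, $\zeta$ and $b'$ depend analytically on $(U,m)$ with values in $\cA_5$. Likewise $b_3$, $\bC$, $\bP$ and $G$ depend analytically with values in $\cA_4$. The matrix $\bP^*$ of the affine motion is constant in space, bounded, and uniformly positive definite. Write \eqref{pi2} as
\[
-\cD\cdot(\bP^*\cD\pi)=G+\cD\cdot\big((\bP-\bP^*)\cD\pi\big).
\]
By Lemma \ref{lem-op} and a Neumann series, $\cD\pi\in\cA_4$ depends analytically on $(U,m)$. This proves the first assertion.

For the second, we check that $\mathcal L(\theta)$ preserves the degree. For the affine motion, $h^*$, $\bC^*$, $\bP^*$ and $G^*$ are constant in space, while $\zeta^*$, $\hat v^*$, $b^*$ and $\cD\pi^*$ are linear. Let the variation of $U$ belong to $\cP_n$. Then the variations of $h$, $\bC$, $\bP$ and $G$ lie in $\cP_{n-1}$, and those of $\zeta$ and $b$ lie in $\cP_n$. By Lemma \ref{lem-op}, the variation of $\cD\pi$ lies in $\cP_n$. So $\mathcal L(\theta)\cP_n\subset\cP_n$.

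Let $\sigma_i\in\{5,6\}$ be the index of the $i$-th component of $\mathbf X$. The first assertion with $\rho\equiv1$ gives, for the $L^2$ operator norms,
\[
(k+1)^{\sigma_i-1}\|\Pi_k\mathcal L_{ij}(\theta)\Pi_n\|\le Ce^{n-k}(n+1)^{\sigma_j},
\]
and the left side vanishes for $k>n$. A weight $\rho\ge2$ multiplies this entry by $e^{-\rho(n-k)}$. The sum over $k\le n$ is therefore bounded independently of $\rho$.
\end{proof}

Set $K=4C_*$ and $\rho(\theta)=2+K(1-\theta)$, and fix $R>8e^{2+K}$. By Lemmas \ref{lem-data} and \ref{lem-alg}(5),
\[
\|U_0-U^*(0)\|_{\mathbf X}+\|m-1\|_{\cA_5}\le C\delta .
\]
Near $(U^*,1)$ we have $\|D_U\cF\|\le2C_*$. By Lemma \ref{lem-alg}(4), the map
\[
U\longmapsto U_0+\int_0^\theta\cF(U,m)\,d\theta'
\]
has Lipschitz constant at most $1/2$ on a small ball of $\mathbf X$ around $U^*$. It moves $U^*$ by $O(\delta)$. For small $\delta$ it has a fixed point, which solves \eqref{sys} on the whole of $[0,1)$ and satisfies
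\begin{equation}\label{close}
\|U-U^*\|_{\mathbf X}\le C\delta .
\end{equation}
The map $\chi$ is $C^1$-close to an invertible linear map, and $h>0$. Hence $\Psi$ is an analytic embedding of $\overline\B$ at each time.

\subsection{Return to the Euler equations}

It remains to show that $\diver v=-3$ and that the boundary moves with $v$. Let $\widetilde D=\partial_s+\tau b\cdot\nabla_{x,z}$ and $\tilde v=\widetilde D\Psi$. Since $b$ is tangent to $\partial\B$, the boundary moves with $\tilde v$. Since the Jacobian is $\mu m$ and $\diver_{x,z}(mb)=0$, we have $\diver\tilde v=-3$.

The first two equations of \eqref{sys} say that $v-\tilde v=\kappa e_3$ with $\overline\kappa=0$. So
\[
d:=\diver v+3=\frac{\partial_z\kappa}{\mu h},\qquad \kappa=\mu h\,\mathcal Kd,
\]
where $\mathcal Kf$ is the primitive of $f$ in $z$ with zero mean. The third equation says that $\widetilde Dv+v+\nabla p=0$. Take its divergence and use \eqref{trsq} and \eqref{pi2}. This gives
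\[
\widetilde Dd=(5+2\,\bt_i\cdot\partial_iv-d)\,d+\frac{\partial_zv}{\mu h}\cdot\nabla(\mu h\,\mathcal Kd),\qquad d|_{s=0}=0 .
\]
Regard this as a linear equation $\partial_\theta d=\mathcal L_1d$ with known coefficients. Fix $\theta_1<1$. On subintervals of $[0,\theta_1]$, the operator $\mathcal L_1$ is bounded from $\cA_5$ to $\cA_4$, uniformly over all weights with values in $[1,3/2]$. Call this bound $C_1$. For such weights $d\in\cA_5$, because the weight used in the construction is at least $2$.

Suppose $d$ vanishes at some time. On the following interval of length $1/(4C_1)$, take the weight that decreases from $3/2$ with slope $-2C_1$. Lemma \ref{lem-alg}(4) gives $\|d\|_{\cA_5}\le\frac12\|d\|_{\cA_5}$ on this interval. After finitely many steps, $d=0$ on $[0,\theta_1]$.

Thus $d=\kappa=0$ for all times, and $(v,p)$ solves \eqref{ss}. Undoing the self-similar change of variables, we obtain a solution of \eqref{euler} for all $t\ge1$. Its vorticity is
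\[
\curl u=t\,h^{-1}\bn\times\partial_z\hat v+t^{-2}\,\bt_i\times\partial_i\hat v,
\]
so \eqref{drop-est} follows from \eqref{close}. The vertical segments of $\Omega(t)$ have length $2t\mu h\ell=O(t^{-2})$. Finally, $\partial_\theta U$ is bounded in $\mathbf Y$. Hence $(\chi,\eta)$ converges as $\theta\to1$ to an analytic embedding of the disc. This completes the proof of Theorem \ref{thm-drop}. \qed

\appendix
\section{Analytic functions graded by the degree}\label{app}

Let $\cP_n$ be the space of polynomials on $\R^3$ of degree at most $n$. Let $\Pi_n$ be the orthogonal projection of $L^2(\B)$ onto $\cP_n\ominus\cP_{n-1}$. In this appendix $\|\cdot\|$ is the norm of $L^2(\B)$. Fix an interval $I\subset[0,1)$ with left endpoint $\theta_0$, and a continuous weight $\rho:I\to[1,\rho_0]$. The Banach space $\cA_\sigma$ consists of the maps $f:I\to L^2(\B)$ such that each $\Pi_nf$ is continuous and
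\[
\|f\|_{\cA_\sigma}=\sum_{n\ge0}(n+1)^\sigma[f]_n<\infty,\qquad [f]_n=\sup_{\theta\in I}e^{(n+1)\rho(\theta)}\|\Pi_nf(\theta)\| .
\]

\begin{lemma}\label{lem-alg}
Let $\sigma\ge4$. The bounds below depend on the weight only through $\rho_0$.
\begin{enumerate}
\item Let $T(\theta)$ be uniformly bounded on $L^2(\B)$ and continuous in $\theta$ on each $\cP_n$. If $T\cP_n\subset\cP_{n+j}$ for a fixed $j\ge0$ and all $n$, then $T$ is bounded on $\cA_\sigma$.
\item Each partial derivative is bounded from $\cA_{\sigma+1}$ to $\cA_\sigma$.
\item $\cA_\sigma$ is an algebra: $\|fg\|_{\cA_\sigma}\le C\|f\|_{\cA_\sigma}\|g\|_{\cA_\sigma}$.
\item If $\rho'=-K<0$, then $\big\|\int_{\theta_0}^\theta f\big\|_{\cA_{\sigma+1}}\le K^{-1}\|f\|_{\cA_\sigma}$.
\item Elements of $\cA_\sigma$ are real analytic on $\overline\B$, and $\|f\|_{\cA_\sigma}$ controls every $C^k$ norm of $f(\theta)$. A bounded holomorphic function on a complex ball of radius $R'>e^{\rho_0}$ belongs to $\cA_\sigma$, with norm at most $C\sup|f|$.
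\end{enumerate}
\end{lemma}
\begin{proof}
Since $\rho\ge1$, summing a geometric series shows that
\begin{equation}\label{geo}
\|f\|_{\cA_\sigma}\le C(n+1)^\sigma\sup_\theta e^{(n+1)\rho}\max_{k\le n}\|\Pi_kf\|\qquad\text{if $f$ takes values in }\cP_n .
\end{equation}
Applying this to $T\Pi_nf$ proves (1).

For (2), let $f=\Pi_nf$ and write $y=(x,z)$. Then $y\cdot\nabla f-nf\in\cP_{n-1}$, so the divergence theorem gives $\int_{\partial\B}f^2=(2n+3)\|f\|^2$. If $g=\Pi_kg$ with $k<n$, then $f$ is orthogonal to $\partial g$. Hence
\[
\Big|\int_\B g\,\partial f\Big|\le\int_{\partial\B}|fg|\le(2n+3)\|f\|\,\|g\| .
\]
Thus $\|\Pi_k\partial\Pi_n\|\le2n+3$, and (2) follows from \eqref{geo}.

The same bound gives $\|\partial f\|\le C(n+1)^2\|f\|$ for $f\in\cP_n$. By Sobolev embedding, $\|f\|_{L^\infty}\le C(n+1)^4\|f\|$ on $\cP_n$. So \eqref{geo} yields
\[
\|\Pi_jf\,\Pi_lg\|_{\cA_\sigma}\le C(j+l+1)^\sigma(\min(j,l)+1)^4[f]_j[g]_l\le C(j+1)^\sigma(l+1)^\sigma[f]_j[g]_l,
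\]
which proves (3).

Statement (4) follows from $\int_{\theta_0}^\theta e^{-(n+1)K(\theta-\theta')}d\theta'\le1/((n+1)K)$.

For (5), we have $\|\Pi_nf\|_{C^k}\le C_k(n+1)^{2k+4}e^{-n}\|f\|_{\cA_\sigma}$. By Bernstein's inequality for polynomials, $\sum\Pi_nf$ converges in a complex neighborhood of $\overline\B$. Conversely, the homogeneous Taylor component of degree $n$ of a holomorphic $f$ is bounded on $\B$ by $(R')^{-n}\sup|f|$. Hence $\|\Pi_nf\|\le C(R')^{-n}\sup|f|$.
\end{proof}

\begin{lemma}\label{lem-op}
The operators $f\mapsto\overline f$, $\mathcal J$ and $\mathcal K$ are bounded on $\cA_\sigma$. The first preserves the degree, and the other two raise it by at most one. Moreover $\mathcal Jf$ vanishes on $\partial\B$.

Let $\bP^*(\theta)$ be a continuous, bounded and uniformly positive definite matrix, constant in space. Let $\pi\in H^1_0(\B)$ solve
\[
-\cD\cdot(\bP^*\cD\pi)=G+\cD\cdot G',\qquad\cD=(\mu\partial_1,\mu\partial_2,\partial_z),\quad \mu=(1-\theta)^3 .
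\]
Then $\|\cD\pi\|_{\cA_\sigma}\le C(\|G\|_{\cA_\sigma}+\|G'\|_{\cA_\sigma})$. If $G\in\cP_{n-1}$ and $G'\in\cP_n$, then $\cD\pi\in\cP_n$.
\end{lemma}
\begin{proof}
The first three operators are bounded on $L^2(\B)$, because the vertical segments have length at most $2$. They commute with multiplication by functions of $x$. With $\ell^2=1-|x|^2$, the mean of $z^{2j}$ is $\ell^{2j}/(2j+1)$ and that of $z^{2j+1}$ is zero, while
\[
\mathcal J(z^{2j})=\frac{z^{2j+1}-\ell^{2j}z}{2j+1},\qquad \mathcal J(z^{2j+1})=\frac{z^{2j+2}-\ell^{2j+2}}{2j+2}.
\]
These are polynomials of the stated degree, and the last two vanish on $\partial\B$. Also $\mathcal Kf=\int_0^zf-\overline{\int_0^zf}$. So Lemma \ref{lem-alg}(1) applies.

For the Dirichlet problem, test the equation with $\pi$ and use $\|\pi\|\le2\|\partial_z\pi\|$. This gives $\|\cD\pi\|\le C(\|G\|+\|G'\|)$, with $C$ independent of $\mu$. For each $\mu>0$, the map
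\[
f\longmapsto\cD\cdot\big(\bP^*\cD((1-|x|^2-z^2)f)\big)
\]
sends $\cP_{n-1}$ to itself and is injective, hence bijective. So a right side in $\cP_{n-1}$ gives $\pi\in\cP_{n+1}$ and $\cD\pi\in\cP_n$. We conclude by Lemma \ref{lem-alg}(1).
\end{proof}

\end{document}
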